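\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ri}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sine}{\mathrm{Sine}}
\newcommand{\Airy}{\mathrm{Airy}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
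\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\oo}{o}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title{Classification of Solutions to the Microscopic\\ Loop Equations at Every Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every real $\beta>0$, the bulk loop equations determine the $\Sine_\beta$ point process and the edge loop equations determine the $\Airy_\beta$ point process. Bourgade and Huang proved this for rational $\beta$ and conjectured it in general.

We also remove their assumption that the solution comes from a point configuration: a random Nevanlinna function which solves the equations is automatically generated by particles of unit mass. More generally, we find all Nevanlinna solutions when the deterministic term of the equations is an arbitrary entire function. Apart from constants and affine changes of variable, they are $\Sine_\beta$, $\Airy_\beta$ and the finite Gaussian $\beta$-ensembles. As a consequence we obtain a necessary and sufficient criterion, free of moment assumptions, for convergence of Stieltjes transforms to the two universal limits.
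\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The local eigenvalue statistics of large random matrices are governed by two families of point processes indexed by an inverse temperature $\beta>0$. These are $\Sine_\beta$ in the bulk \cite{VV} and $\Airy_\beta$ at a soft edge \cite{RRV}. Convergence to them is usually proved by exact formulas or by comparison with a Gaussian ensemble; see \cite{EY}. An intrinsic description of the limits gives another route, since one then only has to check that every limit point fits the description.

Bourgade and Huang \cite{BH} recently found such a description in terms of \emph{loop equations}. These are the integration by parts identities for Stieltjes transforms, whose rigorous use goes back to Johansson \cite{Jo}. For rational $\beta$, they showed that a point process which satisfies the microscopic bulk or edge loop equations must be $\Sine_\beta$ or $\Airy_\beta$. Their proof derives a linear differential system for averaged ratios of characteristic polynomials. The exponents $1$ and $-\beta/2$ in these ratios must add up to zero, which requires $\beta$ to be rational. They conjectured that the characterization holds for all $\beta>0$ \cite[Conjecture 1.13]{BH}.

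A second description comes from statistical mechanics. Dereudre, Hardy, Lebl\'e and Ma\"ida \cite{DHLM} showed that $\Sine_\beta$ satisfies the Dobrushin--Lanford--Ruelle (DLR) equations. Erbar, Huesmann and Lebl\'e \cite{EHL} showed that it is the only minimizer of a free energy. Assiotis \cite{As} proved that it is the only stationary DLR solution of finite energy, and Chabredier and Lebl\'e \cite{CL} proved uniqueness, without assuming stationarity, under a logarithmic bound on the number fluctuations. These works concern the bulk, and they start from a point process whose conditional laws are prescribed. The problem of relating them rigorously to the loop equations is raised in \cite{As}.

In this paper we prove the conjecture of Bourgade and Huang, in the bulk and at the edge, under weaker hypotheses than conjectured. We show that the loop equations produce both the particles and their Gibbs property. We then prove uniqueness by monotonicity at the edge and by convexity in the bulk.

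\subsection{Main results}

Fix a real number $\beta>0$ and put $\kappa=2/\beta$. A \emph{Nevanlinna function} is a holomorphic map $s:\bC_+\to\bC_+\cup\bR$, extended to the lower half-plane by $s(\bar w)=\overline{s(w)}$. It has a unique representation
\begin{equation}\label{e:rep}
s(w)=b+cw+\int_\bR\Big(\frac1{x-w}-\frac{x}{1+x^2}\Big)\rd\mu(x),
\end{equation}
with $b\in\bR$, $c\ge0$, and $\mu$ a positive measure such that $\int(1+x^2)^{-1}\rd\mu<\infty$. Following \cite{BH}, we call $s$ \emph{particle-generated} if $\mu$ is a locally finite sum of unit Dirac masses. Nevanlinna functions carry the topology of locally uniform convergence.

Given an entire function $Q$, define for $w,z\in\bC\setminus\bR$
\begin{equation}\label{e:TD}
\begin{split}
T(w)&=s(w)^2+(\kappa-1)s'(w)-Q(w),\\
D_ws(z)&=\partial_z\frac{s(w)-s(z)}{w-z}=\int\frac{\rd\mu(x)}{(x-w)(x-z)^2}.
\end{split}
\end{equation}
We let $D_w$ act on smooth functions of finitely many values of $s$ by the chain rule, reading $\overline{s(z)}$ as $s(\bar z)$.

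\begin{definition}\label{d:sol}
A random Nevanlinna function $s$ is a \emph{solution} of the loop equations with parameter $Q$ if $s(\ri)$ has finite moments of all orders and
\begin{equation}\label{e:loop}
\bE\big[T(w)\Phi+\kappa D_w\Phi\big]=0,\qquad w\in\bC\setminus\bR,
\end{equation}
for every $p\ge1$ and every $\Phi=s(w_2)\cdots s(w_p)$ with $w_j\in\bC\setminus\bR$. We call $p$ the \emph{level} of the equation.

It is a \emph{weak solution} if, with no integrability assumed, \eqref{e:loop} holds for every \emph{compactly supported test function}
\[
\Phi=\varphi(s(z_1),\dots,s(z_k)),\qquad k\ge1,\quad z_j\in\bC_+,\quad \varphi\in C_c^\infty(\bC^k).
\]
\end{definition}

For compactly supported test functions the integrand in \eqref{e:loop} is bounded. We show in Lemma~\ref{l:weak} that the two notions of solution coincide. The \emph{bulk} equations are the case $Q=-1$, and the \emph{edge} equations are the case $Q(w)=w$. Assumptions 1.4 and 1.10 of \cite{BH} say that $s$ is a particle-generated solution in these two cases.

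We normalize $\Sine_\beta$ to have intensity $1/\pi$, and $\Airy_\beta$ so that its points decrease to $-\infty$. We write $0>\fa_1>\fa_2>\cdots$ for the zeros of the Airy function.

\begin{theorem}\label{t:main}
For every real $\beta>0$, the bulk and the edge loop equations each have exactly one solution in law, which is also their only weak solution. It is particle-generated, with $\mu=\sum_j\delta_{x_j}$.
\begin{enumerate}
\item[\rm(i)] In the bulk, $\mu$ is the $\Sine_\beta$ process. With the labels $\cdots<x_{-1}<0\le x_0<x_1<\cdots$,
\begin{equation}\label{e:sbulk}
s(w)=\lim_{J\to\infty}\sum_{|j|\le J}\frac1{x_j-w}.
\end{equation}
\item[\rm(ii)] At the edge, $\mu$ is the $\Airy_\beta$ process. With the labels $x_1>x_2>\cdots$,
\begin{equation}\label{e:sedge}
s(w)=\sum_{j\ge1}\Big(\frac1{x_j-w}-\frac1{\fa_j}\Big)-\frac{\Ai'(0)}{\Ai(0)}.
\end{equation}
\end{enumerate}
\end{theorem}

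Denote these solutions by $s_{\rm bulk}$ and $s_{\rm edge}$. The next theorem treats every $Q$.

\begin{theorem}\label{t:class}
Let $\beta>0$ and let $Q$ be entire. The loop equations have a solution exactly in the following cases, and the solutions in law are the ones listed.
\begin{enumerate}
\item[\rm(a)] $Q\ge0$ is constant, and $s=\pm\sqrt Q$ with an arbitrary random sign.
\item[\rm(b)] $Q=-\lambda^{-2}$ with $\lambda>0$, and $s(w)=\lambda^{-1}s_{\rm bulk}(w/\lambda)$.
\item[\rm(c)] $Q(w)=\lambda^{-3}(w-a)$ with $a\in\bR$ and $\lambda\in\bR\setminus\{0\}$, and $s(w)=\lambda^{-1}s_{\rm edge}((w-a)/\lambda)$.
\item[\rm(d)] $Q(w)=c^2(w-a)^2-c(2N+1-\kappa)$ with $c>0$, $a\in\bR$ and an integer $N\ge0$, and
\[
s(w)=c(w-a)+\sum_{j=1}^N\frac1{x_j-w},
\]
where $(x_1,\dots,x_N)$ has density proportional to $\prod_{i<j}|x_i-x_j|^\beta\prod_je^{-\beta c(x_j-a)^2/2}$.
\end{enumerate}
\end{theorem}

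Uniqueness yields the following convergence criterion. Part (ii) extends \cite[Theorems 1.9 and 1.12]{BH} to all $\beta>0$ and to arbitrary Nevanlinna functions.

\begin{theorem}\label{t:conv}
Let $\beta>0$, and let $(Q,s_*)$ be $(-1,s_{\rm bulk})$ or $(w,s_{\rm edge})$. Let $s_N$ be random Nevanlinna functions with measures $\mu_N$, and evaluate $T$ and $\Phi$ at $s_N$.
\begin{enumerate}
\item[\rm(i)] The sequence $s_N$ converges in law to $s_*$ if and only if $s_N(\ri)$ is tight and
\[
\bE[T(w)\Phi+\kappa D_w\Phi]\longrightarrow0
\]
for every $w\in\bC\setminus\bR$ and every compactly supported test function $\Phi$.
\item[\rm(ii)] Suppose that there are events $\Omega_N$ with $\bP(\Omega_N)\to1$ such that $s_N(\ri)\one_{\Omega_N}$ has finite moments of all orders. Suppose that, for all fixed $p\ge1$ and $w_1,\dots,w_p\in\bC\setminus\bR$, with $\Phi=\prod_{j=2}^ps_N(w_j)$,
\[
\big|\bE[\one_{\Omega_N}(T(w_1)\Phi+\kappa D_{w_1}\Phi)]\big|\le\oo(1)\Big(1+\bE\big[\one_{\Omega_N}\max_j|s_N(w_j)|^{p+1}\big]\Big).
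\]
Then $s_N$ converges in law to $s_*$.
\end{enumerate}
Whenever $s_N\to s_*$ in law, $\mu_N$ converges in law, for the vague topology, to $\Sine_\beta$ or $\Airy_\beta$ respectively.
\end{theorem}

The criterion is qualitative, and we do not obtain a rate of convergence. The remaining hypotheses of Theorem~\ref{t:main} are the range of $\beta$, the sign of $\Im s$, and the use of infinitely many levels. None of them can be dropped.

\begin{remark}[The range of $\beta$]
Uniqueness fails at $\beta=0$ by \cite[Remark 1.6]{BH}. It also fails at $\beta=\infty$, that is $\kappa=0$. There $-\cot(w-\theta)$ solves the bulk equations for any real random variable $\theta$.
\end{remark}

\begin{remark}[Positivity]\label{r:dual}
If $\tilde s$ is a solution for the parameters $(4/\beta,Q/\kappa^2)$, direct substitution shows that $-\kappa\tilde s$ satisfies \eqref{e:loop} for the parameters $(\beta,Q)$. Its imaginary part has the opposite sign, and its poles carry mass $-2/\beta$. In the bulk these poles form a dilated $\Sine_{4/\beta}$ process.
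\end{remark}

\begin{proposition}\label{p:trunc}
For every $\beta>0$ and $p_0\ge1$, there is a particle-generated Nevanlinna function with finite moments which satisfies the bulk equations of all levels $p\le p_0$, but whose measure is not $\Sine_\beta$. The same holds at the edge, with $\Airy_\beta$.
\end{proposition}

\subsection{Proof ideas}

The argument has three steps, and none of them depends on the arithmetic of $\beta$.

\step{Step 1: the loop equations create particles.}
The Helffer--Sj\"ostrand formula turns \eqref{e:loop} into an integration by parts formula for the random measure $\mu$. We apply it to a vector field which depends on $\mu$ and dilates a very small neighborhood of each point. As the neighborhoods shrink, only the diagonal terms survive. They show that the mass $m=\mu(\{x\})$ satisfies
\[
\Big(1-\frac\beta2\Big)m+\frac\beta2m^2=1\qquad\text{for $\mu$-almost every }x.
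\]
The roots are $1$ and $-2/\beta$, as in Remark~\ref{r:dual}, so $\mu$ is a simple point process. A similar quantization of mass was found, by a duality argument, for the Dean--Kawasaki equation \cite{KLR}. For a different classification of solutions of loop equations, at finite $N$ and by integration contours, see \cite{Ey}.

\step{Step 2: the loop equations imply the Gibbs property.}
Condition on the configuration outside an interval and on the number of particles inside. The ordered particles inside range over a connected open set. On this set, integration by parts prescribes the logarithmic gradient of their law, and hence the law itself. We also need a rigidity estimate. It comes from the moment method of Bourgade, Mody and Pain \cite{BMP}, as adapted to the limiting processes in \cite{BH,BSZ}. We include a short proof of the weak form that we use.

\step{Step 3: the Gibbs state is unique.}
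At the edge, the conditional law of the top $n$ particles is increasing in the positions of the others, and it commutes with translations. Moving each of the other particles by at most $\delta$ therefore moves the top ones by at most $\delta$, in the sense of stochastic order. Since $x_j-\fa_j\to0$, we may let $\delta\to0$ as $n\to\infty$. This is a static counterpart of the coupling used by Huang and Zhang \cite{HZ} for the $\Airy_\beta$ line ensemble.

In the bulk, uniqueness of the Gibbs state is due to Assiotis \cite{As} and to Chabredier and Lebl\'e \cite{CL}. We give a short direct proof in our setting. First, the loop equation at $w\to\ri\infty$ gives stationarity. This replaces the argument of Fr\"ohlich--Pfister type \cite{FP} used in \cite{CL}. Then, as in \cite{As}, we dilate a long block of particles and compare its gap averages with those of a fixed reference law. We make the comparison by the Brascamp--Lieb inequality on a convex set of rigid configurations. The use of convexity for such conditional measures goes back to \cite{BEY}.

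\subsection*{Outline of the paper}
Section~\ref{s:mom} contains moment bounds, compactness and the existence of solutions. In Section~\ref{s:part} we prove that every solution is particle-generated. Section~\ref{s:gibbs} establishes rigidity and the Gibbs property. Uniqueness is proved in Section~\ref{s:edge} at the edge and in Section~\ref{s:bulk} in the bulk. The main results are deduced in Section~\ref{s:proofs}.

\subsection*{Notation}
We write $\mu(f)=\int f\,\rd\mu$, $\|X\|_q=\bE[|X|^q]^{1/q}$, and
\[
Y=1+|s(\ri)|,\qquad P(w)=s(w)^2-Q(w).
\]
Constants $C$ may depend on $\beta$, $Q$ and fixed test functions. The implied constants in almost sure estimates may be random.

\section{Moment bounds and existence}\label{s:mom}

\subsection{Properties of Nevanlinna functions}

Since $s(\ri)=b+\ri\big(c+\int(1+x^2)^{-1}\rd\mu\big)$, each of $|b|$, $c$ and $\int(1+x^2)^{-1}\rd\mu$ is at most $Y$. The integrand in \eqref{e:rep} equals $(1+x^2)^{-1}\big(w+\frac{1+w^2}{x-w}\big)$, and $\Im s(w)/\Im w=c+\int|x-w|^{-2}\rd\mu$. Hence
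\begin{equation}\label{e:det}
|s(w)|\le3|s(\ri)|\frac{1+|w|^2}{|\Im w|},\qquad
|s'(w)|\le\frac{\Im s(w)}{\Im w},\qquad
|D_ws(z)|\le\frac1{|\Im w|}\,\frac{\Im s(z)}{\Im z}.
\end{equation}
After an affine change of variable, the first bound also gives $|s(\ri)|\le C_z|s(z)|$ for each $z\in\bC_+$. By Montel's theorem the sets $\{|s(\ri)|\le R\}$ are compact. For a compactly supported test function $\Phi$, the map $s\mapsto T(w)\Phi+\kappa D_w\Phi$ is therefore bounded and continuous. The map $s\mapsto\mu$ is continuous for the vague topology; see \cite[Lemma 2.1]{BH}.

By linearity and Cauchy's formula, a solution satisfies \eqref{e:loop} for every polynomial $\Phi$ in values of $s$ and of its derivatives, where $D_ws^{(k)}(z)=\partial_z^kD_ws(z)$.

\subsection{Moment bounds}

\begin{lemma}\label{l:mom}
Let $s$ be a solution. Then $Q$ is a real polynomial of degree at most two. For $w\in\bC_+$, $\eta=\Im w$ and integers $q\ge1$,
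\begin{align}
\|P(w)\|_{2q}^2&\le\frac{Cq}{\eta^2}\,\big\||s(w)|\Im s(w)\big\|_q,\label{e:P1}\\
\|P(w)\|_{2q}&\le C\Big(\frac{\sqrt{q|Q(w)|}}\eta+\frac q{\eta^2}\Big).\label{e:P2}
\end{align}
In particular, $\bE[e^{tY}]<\infty$ for all $t>0$.
\end{lemma}

\begin{proof}
The equation of level one reads $Q(w)=\bE[s(w)^2+(\kappa-1)s'(w)]$. So $Q$ is real on $\bR$, and $|Q(w)|\le C(1+|w|^2)^2|\Im w|^{-2}$ by \eqref{e:det}. On the circle $|w|=R\ge1$ we have $|R^2-w^2|=2R|\Im w|$, and thus $|Q(w)(R^2-w^2)^2|\le CR^6$. By the maximum principle, $|Q(w)|\le CR^2$ for $|w|\le R/2$. This bounds the degree.

Now take $\Phi=P(w)^{q-1}\overline{P(w)}^{\,q}$ in \eqref{e:loop}. Put $X=\|P(w)\|_{2q}$ and $Z=\||s(w)|\Im s(w)\|_q$, so that $\|\Im s(w)\|_{2q}\le\sqrt Z$. By \eqref{e:det} and H\"older's inequality,
\[
X^{2q}\le C\eta^{-1}\sqrt Z\,X^{2q-1}+Cq\,\eta^{-2}Z\,X^{2q-2}.
\]
This gives \eqref{e:P1}. Since $Z\le|Q(w)|+X$, it also gives \eqref{e:P2}. At $w=\ri$ we get $\|s(\ri)\|_{4q}^2\le Cq$, so $Y$ has sub-Gaussian tails.
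\end{proof}

\begin{lemma}\label{l:weak}
A random Nevanlinna function is a solution if and only if it is a weak solution.
\end{lemma}

\begin{proof}
Let $s$ be a solution. By Lemma~\ref{l:mom} we may sum the exponential series. This gives \eqref{e:loop} for $\Phi=e^{\ri\Lambda}$, where $\Lambda$ is any real-valued linear combination of real and imaginary parts of values of $s$. Fourier inversion then gives \eqref{e:loop} for compactly supported test functions.

Conversely, let $s$ be a weak solution and put $u=s(\ri)$. Choose $\theta\in C_c^\infty((1/2,4))$ with $0\le\theta\le1$ and $\theta=1$ on $[1,2]$. For $R\ge1$, take $w=\ri$ and $\Phi=\theta(|u|/R)u^{-2}$. By \eqref{e:det},
\[
T(\ri)\Phi+\kappa D_\ri\Phi=\theta(|u|/R)+\OO(R^{-1})\one_{|u|\ge R/2}.
\]
Hence $\bP(R\le|u|\le2R)\le CR^{-1}\bP(|u|\ge R/2)$. Summing over $R,2R,4R,\dots$ gives
\[
\bP(|u|\ge R)\le2CR^{-1}\bP(|u|\ge R/2).
\]
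By iteration, $u$ has finite moments of all orders. Finally, multiply a polynomial $\Phi$ by a smooth cutoff at radius $R$ in its variables. Dominated convergence as $R\to\infty$ gives \eqref{e:loop} for $\Phi$.
\end{proof}

\subsection{Limit points and the Gaussian ensembles}

\begin{lemma}\label{l:limit}
Suppose that $s_N$ satisfies the condition in Theorem~\ref{t:conv}(i), or the hypothesis of Theorem~\ref{t:conv}(ii). Then $(s_N)$ is tight, and each of its limit points in law is a solution.
\end{lemma}

\begin{proof}
In case (i), tightness follows from the compactness of $\{|s(\ri)|\le R\}$. The integrands are bounded and continuous, so every limit point is a weak solution.

In case (ii), we may condition on $\Omega_N$ and so assume that it is the whole space. Put $u=s_N(\ri)$. For $q\ge2$, take $p=2q-1$, $w_1=\ri$ and $\Phi=u^{q-2}\bar u^q$. By \eqref{e:det},
\[
\bE|u|^{2q}\le C_q\,\bE(1+|u|)^{2q-1}+\oo(1)\big(1+\bE|u|^{2q}\big).
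\]
Thus $\limsup_N\bE|u|^{2q}<\infty$ for every $q$. By \eqref{e:det}, the sequence is tight and all integrands are uniformly integrable. The equations therefore pass to the limit.
\end{proof}

\begin{lemma}\label{l:exist}
The function in Theorem~\ref{t:class}(d) is a solution. The bulk equations have a solution whose measure is $\Sine_\beta$, and the edge equations have a solution whose measure is $\Airy_\beta$.
\end{lemma}

\begin{proof}
Let $\rho$ be the density in (d), and let $\sigma(w)=\sum_j(x_j-w)^{-1}$. The function $\rho$ is continuous and has an integrable gradient, so
\[
\int\sum_j\partial_{x_j}\Big(\frac{\Phi\rho}{x_j-w}\Big)\rd x=0.
\]
The derivatives of $\Phi$ contribute $-\bE[D_w\Phi]$. The other terms contribute the expectation of $\Phi$ times
\[
-\Big(1-\frac\beta2\Big)\sigma'(w)-\frac\beta2\sigma(w)^2-\beta c\big(N+(w-a)\sigma(w)\big)=-\frac\beta2T(w).
\]
This proves \eqref{e:loop}.

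For $a=0$ and $c=1/(2N)$, the polynomial in (d) tends to $-1$ as $N\to\infty$, and the particles converge to $\Sine_\beta$ \cite{VV}. For $a=-2N^{2/3}$ and $c=N^{-1/3}/2$, it tends to $w$, and the particles converge to $\Airy_\beta$ \cite{RRV}. In both cases the hypothesis of Theorem~\ref{t:conv}(ii) holds, and Lemma~\ref{l:limit} provides the solution.
\end{proof}

The last two assertions of Lemma~\ref{l:exist} also follow from \cite[Theorems 3.1 and 3.2]{BH}.

\section{Particle structure}\label{s:part}

In this section $s$ is a solution for an arbitrary $Q$. We first derive an integration by parts formula for $\mu$, and then use it to show that $\mu$ is a simple point process.

\subsection{Integration by parts}

For a bounded open interval $I$, put
\[
r_I(w)=s(w)-\int_I\frac{\rd\mu(x)}{x-w}.
\]
This function is holomorphic on $(\bC\setminus\bR)\cup I$ and real on $I$. By \eqref{e:rep}, we have $\mu(I)\le CY$, and $|r_I|\le CY$ on each compact subset of $I$. For $f\in C_c^\infty(I)$, define
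\begin{equation}\label{e:A}
A(f)=\Big(1-\frac\beta2\Big)\mu(f')+\frac\beta2\iint_{I^2}\frac{f(x)-f(y)}{x-y}\,\rd\mu(x)\rd\mu(y)-\beta\mu(fr_I).
\end{equation}
On the diagonal, a difference quotient always means the derivative. Let $\nabla_f$ act on functions of linear statistics by the chain rule and the formula $\nabla_f\mu(h)=\mu(fh')$.

\begin{lemma}\label{l:ibp}
Let $f\in C_c^\infty(I)$ and let $g,h_1,\dots,h_k\in C_c^\infty(\bR)$ be real, with $k\ge0$. For $\Phi=e^{\ri\mu(g)}\prod_j\mu(h_j)$, we have
\begin{equation}\label{e:ibp}
\bE[A(f)\Phi+\nabla_f\Phi]=0.
\end{equation}
\end{lemma}

\begin{proof}
Fix a cutoff $\chi\in C_c^\infty(\bR)$ equal to $1$ near $0$. For $h\in C_c^\infty(\bR)$, put
\[
\tilde h(x+\ri y)=\chi(y)\sum_{j=0}^3h^{(j)}(x)\frac{(\ri y)^j}{j!},\qquad
\langle h,F\rangle=\frac1\pi\int_\bC\bar\partial\tilde h(w)F(w)\,\rd^2w.
\]
We have $\bar\partial\tilde h=\OO(|y|^3)$. Together with \eqref{e:det}, this justifies each use of Fubini's theorem below.

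Let $F$ be holomorphic near $\supp\tilde h$. The Cauchy--Pompeiu formula gives $\langle h,F\rangle=0$ and $\langle h,F/(x-\cdot)\rangle=h(x)F(x)$ for real $x$. In particular,
\[
\langle h,s\rangle=\mu(h),\qquad\langle h,s'\rangle=-\mu(h'),\qquad
\Big\langle h,\frac1{(x-\cdot)(y-\cdot)}\Big\rangle=-\frac{h(x)-h(y)}{x-y}.
\]
The functions $r_I$ and $Q$ are holomorphic near $\supp\tilde f$. Expanding the square of $s=r_I+\int_I(x-\cdot)^{-1}\rd\mu(x)$, we find $\langle f,T\rangle=-\kappa A(f)$. By \eqref{e:TD}, pairing $D_ws(z)$ with $f$ in the variable $w$ and with $h$ in the variable $z$ gives $-\mu(fh')$.

Now pair \eqref{e:loop} with $f$ in $w$, and with $h_1,\dots,h_k$ in $w_2,\dots,w_{k+1}$. This gives \eqref{e:ibp} for $g=0$. For general $g$ we sum the exponential series, using $|\mu(g)|\le CY$ and Lemma~\ref{l:mom}.
\end{proof}

\subsection{Quantization of mass}

\begin{proposition}\label{p:quant}
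Almost surely, $\mu$ is a locally finite sum of unit masses at distinct points.
\end{proposition}

\begin{proof}
Apply \eqref{e:ibp} with $\Phi=e^{\ri\mu(g)}\mu(h)$, where $f,h\in C_c^\infty(I)$. In terms of $G(x,y)=f(x)h(y)$, it reads
\begin{equation}\label{e:kernel}
\bE\big[e^{\ri\mu(g)}\big(B_1(G)+B_2(G)\big)\big]=0,
\end{equation}
where, with all variables integrated over $I$ against $\mu$,
\begin{align*}
B_1(G)&=\Big(1-\frac\beta2\Big)\iint\partial_1G(x,y)+\frac\beta2\iiint\frac{G(x,y)-G(x',y)}{x-x'}+\int(\partial_2G)(x,x),\\
B_2(G)&=\iint G(x,y)\big(\ri g'(x)-\beta r_I(x)\big).
\end{align*}
For $G$ supported in a fixed compact subset of $I^2$, we have
\[
|B_1(G)|\le CY^3\|G\|_{C^1},\qquad|B_2(G)|\le CY^3\|G\|_\infty.
\]
Sums of products $f(x)h(y)$ are dense, so \eqref{e:kernel} holds for all $G\in C_c^\infty(I^2)$.

Take $\chi\in C_c^\infty(I)$ and $\psi\in C_c^\infty(\bR)$ with $\psi(0)=1$, and put
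\[
G_\varepsilon(x,y)=\chi(x)\,(x-y)\,\psi\Big(\frac{x-y}\varepsilon\Big).
\]
For small $\varepsilon$, the supports lie in a fixed compact subset of $I^2$. Moreover $\|G_\varepsilon\|_\infty=\OO(\varepsilon)$ and $\|G_\varepsilon\|_{C^1}=\OO(1)$. In particular $B_2(G_\varepsilon)\to0$. We have $(\partial_2G_\varepsilon)(x,x)=-\chi(x)$, and pointwise as $\varepsilon\to0$,
\[
\partial_1G_\varepsilon(x,y)\to\chi(x)\one_{x=y},\qquad
\frac{G_\varepsilon(x,y)-G_\varepsilon(x',y)}{x-x'}\to\chi(x)\one_{x=x'=y}.
\]
Write $m(x)=\mu(\{x\})$. Dominated convergence in \eqref{e:kernel} gives
\[
\bE\Big[e^{\ri\mu(g)}\int\chi(x)\Big(\big(1-\tfrac\beta2\big)m(x)+\tfrac\beta2m(x)^2-1\Big)\rd\mu(x)\Big]=0.
\]
The inner integral is an integrable function of $\mu$, and $g$ is arbitrary. So this integral vanishes almost surely. Let $I$ and $\chi$ range over countable dense families. Almost surely,
\[
(m(x)-1)\Big(\frac\beta2m(x)+1\Big)=0\qquad\text{for $\mu$-almost every }x.
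\]
Since $m\ge0$, we conclude that $m=1$ holds $\mu$-almost everywhere.
\end{proof}

\section{Local law and Gibbs property}\label{s:gibbs}

\subsection{Local law}

The following is a weak form of \cite[Propositions 3.3 and 3.4]{BH}.

\begin{proposition}\label{p:rigid}
Let $s$ be a solution and let $0<\varepsilon<1/3$. Almost surely, the particles can be labelled as in Theorem~\ref{t:main}, and the following holds.
\begin{enumerate}
\item[\rm(i)] In the bulk, $x_j=\pi j+\OO((1+|j|)^\varepsilon)$ and \eqref{e:sbulk} holds. Moreover $\bE\mu([0,t])/t\to1/\pi$.
\item[\rm(ii)] At the edge, $x_j=\fa_j+\OO(j^{\varepsilon-1/3})$ and \eqref{e:sedge} holds.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. Concentration.}
For $w\in\bC_+$, put $s_0(w)=\ri$ in the bulk and $s_0(w)=\sqrt w$ at the edge. Write $\eta=\Im w$. Consider the region where $\eta|s_0(w)|\ge1$ and, at the edge, also $\Re w\le0$. There $|s+s_0|\ge\Im s_0\ge|s_0|/\sqrt2$. Since $P=(s-s_0)(s+s_0)$, \eqref{e:P2} gives, in this region,
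\begin{equation}\label{e:local}
\|s(w)-s_0(w)\|_q\le C_q/\eta.
\end{equation}

\step{Step 2. Counting.}
We use Pleijel's inequality \cite{Pl}. If $E<E'$ and $\Gamma\subset\bC_+$ is a path from $E+\ri\eta$ to $E'+\ri\eta'$, then
\begin{equation}\label{e:pleijel}
\Big|\pi\mu([E,E'])-\Im\int_\Gamma s(w)\,\rd w\Big|\le3\eta|s(E+\ri\eta)|+3\eta'|s(E'+\ri\eta')|.
\end{equation}
Indeed, by continuity we may assume that $E$ and $E'$ are not atoms. Deform the contour in the Stieltjes inversion formula into $\Gamma$ and two vertical segments. The segment above $E$ contributes $\int_0^\eta\Re s(E+\ri y)\,\rd y$, and by \eqref{e:rep},
\[
\int_0^\eta\big|\Re s(E+\ri y)-\Re s(E+\ri\eta)\big|\,\rd y\le\frac\pi2\int\frac{\eta^2\,\rd\mu(x)}{(x-E)^2+\eta^2}\le\frac\pi2\,\eta\Im s(E+\ri\eta).
\]
The other segment is treated in the same way, and \eqref{e:pleijel} follows.

Let $t\ge2$. In the bulk, use the polygonal path through $\ri$, $\ri t$, $t+\ri t$, $t+\ri$, and its mirror image. At the edge, use the polygonal path through $-t+\ri t^{-1/2}$, $-t+\ri t$, $\ri t$, $\ri$. These paths lie in the region of Step 1. By \eqref{e:local}, \eqref{e:pleijel} and Minkowski's inequality,
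\begin{align*}
\|\pi\mu([0,t])-t\|_q+\|\pi\mu([-t,0])-t\|_q&\le C_q\log t&&\text{in the bulk},\\
\|\pi\mu([-t,0])-\tfrac23t^{3/2}\|_q&\le C_q\log t&&\text{at the edge}.
\end{align*}
Take $t=\pi k$, respectively $t=(3\pi k/2)^{2/3}$, with $k$ an integer. For $q>2/\varepsilon$, the Borel--Cantelli lemma shows that these counts are almost surely $k+\OO(k^\varepsilon)$. This gives the estimate on $x_j$ in the bulk. At the edge we have $\fa_j=-(3\pi j/2)^{2/3}+\OO(j^{-1/3})$ \cite[\S9.9]{DLMF}. The estimate on $x_j$ thus follows once we know that $\mu([0,\infty))<\infty$.

\step{Step 3. The top particle at the edge.}
Let $w=E+\ri$ with $E\ge1$, and write $s(w)=u+\ri v$. The imaginary and real parts of $P=P(w)$ give $2|u|v\le1+|P|$ and $v^2\le u^2+|P|$. Considering the cases $v\le|u|$ and $v>|u|$, we get $v^2\le|u|v+|P|$. Hence
\[
v\,|s(w)|\le1+2|P|.
\]
By \eqref{e:P1}, $\|P\|_4\le C$ uniformly in $E$. If $[E,E+1]$ contains a particle, then $v\ge1/2$, and so $E\le|s(w)|^2+|P|\le C(1+|P|)^2$. This event has probability at most $CE^{-2}$. By Borel--Cantelli, $\mu([0,\infty))<\infty$ almost surely.

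\step{Step 4. Representation.}
Let $S$ be the right-hand side of \eqref{e:sbulk} or \eqref{e:sedge}. By the partial fraction expansions of $\cot$ and $\Ai'/\Ai$, it equals
\[
-\cot w+\sum_{j\in\mathbb Z}\Big(\frac1{x_j-w}-\frac1{\pi j-w}\Big),\qquad\text{respectively}\qquad
-\frac{\Ai'(w)}{\Ai(w)}+\sum_{j\ge1}\Big(\frac1{x_j-w}-\frac1{\fa_j-w}\Big).
\]
The terms of these series are $\OO((1+|j|)^{\varepsilon-2})$, respectively $\OO(j^{\varepsilon-5/3})$. This holds locally uniformly in $w$, and also uniformly for $w=\ri y$ with $y\ge1$. So the series converge, and they tend to zero as $y\to\infty$. The asymptotics of $\cot$ and $\Ai'/\Ai$ \cite[\S9.7]{DLMF} then give $S(\ri y)-s_0(\ri y)\to0$.

Both $s$ and $S$ are Nevanlinna functions with measure $\mu$, so $s-S$ is affine. By \eqref{e:local}, it tends to zero in probability along $w=\ri y$. Hence $s=S$.
\end{proof}

\subsection{Gibbs property}

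For a bounded open interval $I$, let $\cF_I$ be the completed $\sigma$-field generated by $\mu(I)$ and the restriction of $\mu$ to $\bR\setminus I$. By \eqref{e:sbulk} and \eqref{e:sedge}, $r_I$ is $\cF_I$-measurable in the bulk and at the edge.

For an open interval $I$, let $W_n(I)$ be the set of strictly ordered $n$-tuples in $I$. The order is decreasing at the edge and increasing otherwise. For a real function $V$ on $I$, put
\[
H_V(z)=-\beta\sum_{i<j}\log|z_i-z_j|+\beta\sum_iV(z_i),\qquad z\in W_n(I).
\]

\begin{proposition}\label{p:dlr}
Let $s$ be a solution for any $Q$. Let $I$ be a bounded open interval such that $r_I$ is $\cF_I$-measurable. Given $\cF_I$, on the event $\{\mu(I)=n\}$, the ordered particles in $I$ have density proportional to $e^{-H_V}$ on $W_n(I)$, where $V'=r_I$.
\end{proposition}

\begin{proof}
Let $f\in C_c^\infty(I)$ and $\Psi=\prod_k\mu(h_k)$. Choose $\chi_l\in C_c^\infty(I)$ with $0\le\chi_l\le1$, equal to $1$ near $\supp f$, and with $\chi_l\to\one_I$ pointwise. For $t\in\bR$ and real $g_0\in C_c^\infty(\bR)$, apply Lemma~\ref{l:ibp} with $g=t\chi_l+(1-\chi_l)g_0$. Since $fg'=0$, letting $l\to\infty$ gives
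\[
\bE\Big[\big(A(f)\Psi+\nabla_f\Psi\big)\exp\big(\ri t\mu(I)+\ri\mu(g_0\one_{\bR\setminus I})\big)\Big]=0.
\]
These exponentials form a multiplicative class which generates $\cF_I$. Hence
\begin{equation}\label{e:condibp}
\bE[A(f)\Psi+\nabla_f\Psi\mid\cF_I]=0.
\end{equation}

Let $J_1,\dots,J_n\subset I$ be disjoint open intervals, listed in order, and let $h_k\in C_c^\infty(J_k)$. Fix $i$, and choose $f\in C_c^\infty(J_i)$ equal to $1$ near $\supp h_i$. Put $\varphi(z)=\prod_kh_k(z_k)$.

On $\{\mu(I)=n\}$, let $z\in W_n(I)$ be the particles in $I$; they are distinct by Proposition~\ref{p:quant}. Both $\Psi$ and $\nabla_f\Psi$ vanish unless each $J_k$ contains exactly one particle. So, by \eqref{e:A},
\[
\Psi=\varphi(z),\qquad\nabla_f\Psi=\partial_i\varphi(z),\qquad
A(f)\Psi=\Big(\sum_{k\ne i}\frac\beta{z_i-z_k}-\beta r_I(z_i)\Big)\varphi(z)=-\varphi(z)\,\partial_iH_V(z).
\]
Let $\nu$ be a regular conditional law of $z$ given $\cF_I$. By \eqref{e:condibp}, almost surely
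\[
\int(\partial_i\varphi-\varphi\,\partial_iH_V)\,\rd\nu=0
\]
for all $i$ and all $\varphi$ in any given countable family of such products. By a partition of unity and approximation in $C^1$, the identity holds almost surely for all $\varphi\in C_c^\infty(W_n(I))$. It says that the Radon measure $e^{H_V}\nu$ has zero distributional gradient. Since $W_n(I)$ is open and connected, $e^{H_V}\nu$ is a multiple of Lebesgue measure.
\end{proof}

We need a version with labels. In the bulk and at the edge, put
\[
\cG_n=\sigma\big(x_j:j\notin\{1,\dots,n\}\big),\qquad r_n(w)=s(w)-\sum_{j=1}^n\frac1{x_j-w}.
\]
By \eqref{e:sbulk} and \eqref{e:sedge}, $r_n$ is $\cG_n$-measurable. Let $I_n=(x_0,x_{n+1})$ in the bulk and $I_n=(x_{n+1},\infty)$ at the edge.

\begin{corollary}\label{c:dlr}
Given $\cG_n$, the vector $(x_1,\dots,x_n)$ has density proportional to $e^{-H_V}$ on $W_n(I_n)$, where $V'=r_n$.
\end{corollary}

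\begin{proof}
Let $I$ be a bounded open interval with rational endpoints, contained in $(0,\infty)$ in the bulk case. Consider the event
\[
\{I\subset I_n\}\cap\{x_1,\dots,x_n\in I\}.
\]
It equals $\{\mu(I)=n,\ \mu([0,\inf I])=1\}$ in the bulk, and $\{\mu(I)=n,\ \mu([\sup I,\infty))=0\}$ at the edge. So it belongs to $\cF_I$. On this event, $\cF_I$ and $\cG_n$ have the same trace, and $r_I=r_n$.

Let $\nu$ be the conditional law of $(x_1,\dots,x_n)$ given $\cG_n$. By Proposition~\ref{p:dlr}, almost surely on $\{I\subset I_n\}$, the restriction of $\nu$ to $W_n(I)$ is a multiple of $e^{-H_V}\rd z$. An increasing sequence of such intervals exhausts $I_n$, and the claim follows.
\end{proof}

\section{Unique characterization at the edge}\label{s:edge}

Call a random sequence $x_1>x_2>\cdots$ an \emph{edge Gibbs state} if $x_j-\fa_j\to0$ almost surely and the conclusion of Corollary~\ref{c:dlr} holds for every $n$, with $s$ defined by \eqref{e:sedge}. By Section~\ref{s:gibbs}, every solution of the edge equations gives an edge Gibbs state.

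We use the Holley--Preston inequality \cite{Pr}, \cite[Theorem 2.2]{KR}. Let $\rho,\tilde\rho$ be probability densities on $\bR^n$ such that
\begin{equation}\label{e:holley}
\rho(z\wedge z')\,\tilde\rho(z\vee z')\ge\rho(z)\,\tilde\rho(z')\qquad\text{for all }z,z'\in\bR^n,
\end{equation}
where minima and maxima are taken coordinatewise. Then $\int F\rho\le\int F\tilde\rho$ for every bounded measurable $F$ which is nondecreasing in each coordinate.

\begin{proposition}\label{p:edge}
Any two edge Gibbs states have the same law.
\end{proposition}

\begin{proof}
Let $x$ and $\tilde x$ be independent edge Gibbs states, and put
\[
\delta_n=\sup_{j>n}|x_j-\tilde x_j|.
\]
Then $\delta_n\to0$ almost surely. Condition on all $x_j$ and $\tilde x_j$ with $j>n$. The vectors $(x_i)_{i\le n}$ and $(\tilde x_i+\delta_n)_{i\le n}$ then have densities on $\bR^n$ of the form
\[
\rho(z)\propto\prod_{i<j}(z_i-z_j)_+^\beta\prod_i\omega(z_i),\qquad
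\tilde\rho(z)\propto\prod_{i<j}(z_i-z_j)_+^\beta\prod_i\tilde\omega(z_i),
\]
where
\[
\omega(u)=e^{-\beta V(u)}\one_{u>x_{n+1}},\qquad
\tilde\omega(u)=e^{-\beta\tilde V(u-\delta_n)}\one_{u>\tilde x_{n+1}+\delta_n},
\]
with $V'=r_n$ and $\tilde V'=\tilde r_n$. We check \eqref{e:holley} factor by factor.

For a pair factor, we need
\[
(u\wedge u'-v\wedge v')_+\,(u\vee u'-v\vee v')_+\ge(u-v)_+(u'-v')_+.
\]
This is clear if the right-hand side vanishes, or if $(u,v)$ and $(u',v')$ are comparable. Otherwise, by symmetry, $u>u'>v'>v$. The difference of the two sides is then $(u-u')(v'-v)>0$.

For a one-particle factor, let $u>\tilde x_{n+1}+\delta_n\ge x_{n+1}$. The constants in \eqref{e:sedge} are the same for both states, so they cancel:
\[
\frac{\rd}{\rd u}\log\frac{\tilde\omega(u)}{\omega(u)}
=\beta\big(r_n(u)-\tilde r_n(u-\delta_n)\big)
=\beta\sum_{j>n}\frac{\tilde x_j+\delta_n-x_j}{(u-x_j)(u-\tilde x_j-\delta_n)}\ge0.
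\]
It follows that $\omega(u')\tilde\omega(u)\ge\omega(u)\tilde\omega(u')$ whenever $u>u'$; this is trivial if $\tilde\omega(u')=0$. When $u\le u'$, the required inequality is an equality. This proves \eqref{e:holley}.

Let $F$ be bounded, continuous and nondecreasing on $\bR^k$, and let $n\ge k$. Applying the Holley--Preston inequality and taking expectations, we get
\[
\bE F(x_1,\dots,x_k)\le\bE F(\tilde x_1+\delta_n,\dots,\tilde x_k+\delta_n).
\]
Let $n\to\infty$, and then exchange $x$ and $\tilde x$. The expectations of $F$ agree, and such functions determine the joint distribution functions.
\end{proof}

\section{Unique characterization in the bulk}\label{s:bulk}

\subsection{Translation invariance}

\begin{proposition}\label{p:stat}
If $Q$ is constant and $s$ is a solution, then $s(\cdot+t)$ has the same law as $s$ for every $t\in\bR$.
\end{proposition}

\begin{proof}
By \eqref{e:P2} and \eqref{e:det}, we have $\|s(w)\|_q\le C_q$ and $\|T(w)\|_2\le C/\Im w$ when $\Im w\ge1/2$. Cauchy's formula then gives $\|T'(\ri y)\|_2\le C/y^2$ for $y\ge1$. The variables $X_y=\ri y\,T(\ri y)$ are bounded in $L^2$. Choose $y_k\to\infty$ such that $X_{y_k}$ converges weakly in $L^2$, and call the limit $X$.

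Let $\partial$ be the derivation on polynomial expressions given by $\partial s^{(j)}(z)=s^{(j+1)}(z)$. We have
\[
D_ws(z)=-\frac{s'(z)}{w-z}+\frac{s(w)-s(z)}{(w-z)^2}.
\]
So $\ri y\,D_{\ri y}\Phi\to-\partial\Phi$ in $L^1$ as $y\to\infty$, for every polynomial $\Phi$ in values of $s$ and its derivatives. Multiplying \eqref{e:loop} by $w=\ri y_k$ and passing to the limit, we obtain
\begin{equation}\label{e:gen}
\bE[X\Phi]=\kappa\,\bE[\partial\Phi].
\end{equation}

Take $\Phi=\overline{X_y}=-\ri y\,T(-\ri y)$. As $Q$ is constant, $\partial\Phi=-\ri y\,T'(-\ri y)$. Hence $|\bE[X\overline{X_y}]|\le C/y$. Along $y=y_k$ this gives $\bE|X|^2=0$.

By \eqref{e:gen}, $\bE[\partial\Phi]=0$ for all $\Phi$. Thus every moment $\bE\prod_js(w_j+t)$ is independent of $t$. By Lemma~\ref{l:mom}, these moments determine the finite-dimensional laws.
\end{proof}

\subsection{The law of the gaps}

We use the Brascamp--Lieb inequality \cite[Theorem 4.1]{BL}; see \cite{BoL} for convex domains. Let $\cK\subset\bR^n$ be bounded, open and convex. Let $\nu\propto e^{-H}\rd z$ be a probability measure on $\cK$, where $H\in C^2(\cK)$ has positive definite Hessian. Then, for every smooth $F$ with bounded gradient,
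\begin{equation}\label{e:BL}
\Var_\nu(F)\le\int\big\langle\nabla F,(\nabla^2H)^{-1}\nabla F\big\rangle\,\rd\nu.
\end{equation}

\begin{proposition}\label{p:bulk}
Any two solutions of the bulk equations have the same law.
\end{proposition}

\begin{proof}
Let $s$ be a solution. By Propositions~\ref{p:quant}, \ref{p:rigid} and \ref{p:stat}, $\mu$ is a stationary simple point process of intensity $1/\pi$. Put $g_j=x_{j+1}-x_j$, and define
\[
\rd\bP^0=\pi g_{-1}^{-1}\,\rd\bP.
\]
By the Palm inversion formula \cite[Chapter 13]{DVJ}, $\bP^0$ is a probability measure under which $(g_j)_{j\in\mathbb Z}$ has the Palm law of the gaps. This law is invariant under shifts of the index, and it determines the law of $\mu$. The density of $\bP^0$ is positive and $\cG_n$-measurable. So the almost sure statements of Proposition~\ref{p:rigid} and the conclusion of Corollary~\ref{c:dlr} also hold under $\bP^0$.

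Fix $k\ge1$ and a real $\varphi\in C_c^\infty((0,\infty)^k)$. By \eqref{e:sbulk}, it suffices to show that $\bE^0\varphi(g_1,\dots,g_k)$ does not depend on the solution. For large $n$, put
\[
F(z)=\sum_{i=1}^{n-k}\varphi(z_{i+1}-z_i,\dots,z_{i+k}-z_{i+k-1}),\qquad z\in\bR^n.
\]

\step{Step 1. Dilation to a fixed interval.}
Put $L=\pi(n+1)$, $\ell=n^{1/8}$, and
\[
e_j=x_j-x_0-\pi j,\qquad\lambda=\frac L{x_{n+1}-x_0},\qquad\xi_j=\lambda(x_j-x_0).
\]
Then $\xi_0=0$, $\xi_{n+1}=L$, and $\xi_j-\pi j=\lambda e_j+(\lambda-1)\pi j$. Given $\cG_n$, the vector $\xi=(\xi_1,\dots,\xi_n)$ has density proportional to $e^{-H_U}$ on $W_n((0,L))$. We compare $U$ with the potential $U_0$ of the lattice:
\[
U'(u)=\sum_{j\notin\{1,\dots,n\}}\frac1{\xi_j-u},\qquad
U_0'(u)=\sum_{j\notin\{1,\dots,n\}}\frac1{\pi j-u}.
\]
Both sums are taken symmetrically in $j$. Both $U''$ and $U_0''$ are positive on $(0,L)$.

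Define a $\cG_n$-measurable event and a deterministic open convex set by
\begin{align*}
\mathcal E_n&=\big\{|e_j|\le\max(n,|j|)^{1/8}\text{ for all }j\notin\{1,\dots,n\}\big\},\\
\cK_n&=\big\{z:\ n^{-1}<z_1<\dots<z_n<L-n^{-1},\ \ |z_i-\pi i|<3\ell\text{ for all }i\big\}.
\end{align*}
On $\mathcal E_n$ we have $|\lambda-1|\le C\ell/n$. Proposition~\ref{p:rigid} with $\varepsilon=1/16$ gives $\bP^0(\mathcal E_n)\to1$, and also $\max_{i\le n}|\xi_i-\pi i|=\oo(\ell)$ almost surely. Moreover $\xi_1=\lambda g_0$ and $L-\xi_n=\lambda g_n$, where $g_0$ and $g_n$ have the same law on $(0,\infty)$. Hence
\begin{equation}\label{e:good}
\bP^0\big(\mathcal E_n\cap\{\xi\in\cK_n\}\big)\to1.
\end{equation}
In Steps 2 and 3 we work on $\mathcal E_n$, and all constants are deterministic.

\step{Step 2. The two potentials are close.}
Put $d(u)=\min(u,L-u)$. We claim that
\begin{equation}\label{e:force}
|U'(u)-U_0'(u)|\le\frac{C\ell}{d(u)},\qquad0<u<L.
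\end{equation}
Consider first the exterior indices with $|j|\le3n$. They satisfy $|\xi_j-\pi j|\le C_0\ell$. There are $\OO(\ell)$ of them with $\pi j$ within $2C_0\ell$ of $[0,L]$. Each of these contributes at most $2/d(u)$, since $\xi_j$ and $\pi j$ lie outside $(0,L)$. Each of the others contributes at most $C\ell/(\pi j-u)^2$, and these terms add up to at most $C\ell/d(u)$.

For $|j|>3n$, replacing $\xi_j$ by $\lambda\pi j$ costs at most $C\sum_{j>3n}j^{1/8-2}\le C\ell/n$. After this replacement, the terms $j$ and $-j$ add up to $2u/(\lambda^2\pi^2j^2-u^2)$. The derivative of this expression in $\lambda$ is $\OO(n/j^2)$. So replacing $\lambda$ by $1$ costs at most $C|\lambda-1|\le C\ell/n$. Since $d(u)\le L$, this proves \eqref{e:force}.

Put $\Theta(z)=\beta\sum_i(U-U_0)(z_i)$. On $\cK_n$, the coordinate $z_i$ stays in $(\pi i-3\ell,\pi i+3\ell)$. Each real number lies in $\OO(\ell)$ of these intervals. Therefore
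\begin{equation}\label{e:osc}
\sup_{\cK_n}\Theta-\inf_{\cK_n}\Theta\le C\ell\int_{1/n}^{L-1/n}\frac\ell{d(u)}\,\rd u\le C\ell^2\log n.
\end{equation}

\step{Step 3. Interpolation.}
For $0\le t\le1$, let $\nu_t$ be the probability measure on $\cK_n$ with density proportional to $e^{-H_t}$, where $H_t=H_{U_0}+t\Theta$. Then $\nu_1$ is the law of $\xi$ given $\cG_n$ and $\{\xi\in\cK_n\}$. The measure $\nu_0$ depends only on $n$ and $\beta$.

The potential $(1-t)U_0+tU$ has positive second derivative. So $\nabla^2H_t$ is positive definite, and
\[
\langle v,\nabla^2H_t(z)\,v\rangle\ge\beta\sum_{i=1}^{n-1}\frac{(v_{i+1}-v_i)^2}{(z_{i+1}-z_i)^2}.
\]
We can write $\langle\nabla F(z),v\rangle=\sum_ib_i(z)(v_{i+1}-v_i)$, where $b_i$ is the derivative of $F$ in the $i$th gap. Since $\varphi$ has compact support, $|b_i(z)|(z_{i+1}-z_i)\le C$. By Cauchy--Schwarz,
\[
\langle\nabla F,v\rangle^2\le Cn\,\langle v,\nabla^2H_t\,v\rangle\qquad\text{for all }v\in\bR^n.
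\]
Thus \eqref{e:BL} gives $\Var_{\nu_t}(F)\le Cn$. Together with \eqref{e:osc},
\begin{equation}\label{e:compare}
|\nu_1(F)-\nu_0(F)|\le\int_0^1|\Cov_{\nu_t}(F,\Theta)|\,\rd t\le C\sqrt n\,\ell^2\log n=Cn^{3/4}\log n.
\end{equation}

\step{Step 4. Conclusion.}
We have $|F|\le Cn$. So \eqref{e:good} and \eqref{e:compare} give $\bE^0F(\xi)=\nu_0(F)+\oo(n)$. On $\mathcal E_n$ we also have
\[
|F(\xi)-F(x_1,\dots,x_n)|\le Cn|\lambda-1|\le C\ell.
\]
Finally, $\bE^0F(x_1,\dots,x_n)=(n-k)\,\bE^0\varphi(g_1,\dots,g_k)$ by stationarity of the gaps. We conclude that
\[
\bE^0\varphi(g_1,\dots,g_k)=\lim_{n\to\infty}\frac{\nu_0(F)}n.
\]
The right-hand side does not depend on the solution.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\subsection{Proof of Theorems~\ref{t:main} and \ref{t:conv}}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:weak}, solutions and weak solutions coincide. By Propositions~\ref{p:quant} and \ref{p:rigid}, every solution is particle-generated and is given by \eqref{e:sbulk} or \eqref{e:sedge}. Its law is unique by Propositions~\ref{p:bulk} and \ref{p:edge}. Lemma~\ref{l:exist} shows that a solution exists and identifies its measure.
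\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:conv}]
Under either condition, Lemma~\ref{l:limit} and Theorem~\ref{t:main} show that $(s_N)$ is tight and that $s_*$ is its only limit point in law. Conversely, suppose that $s_N\to s_*$ in law. Then $s_N(\ri)$ is tight. The expectations in (i) tend to zero, because their integrands are bounded and continuous and $s_*$ is a weak solution. The last assertion follows from the continuity of $s\mapsto\mu$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:class}}

\begin{proof}
Let $a\in\bR$ and $\lambda\in\bR\setminus\{0\}$. The map $s\mapsto\lambda s(a+\lambda\,\cdot)$ is a bijection of the set of Nevanlinna functions. It sends solutions with parameter $Q$ to solutions with parameter $\lambda^2Q(a+\lambda\,\cdot)$. Cases (b) and (c) thus follow from Theorem~\ref{t:main}. The functions in (a) are clearly solutions, and those in (d) are solutions by Lemma~\ref{l:exist}. By Lemma~\ref{l:mom}, it remains to study a solution $s$ when $Q$ is a nonnegative constant or a real quadratic polynomial.

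\step{Case 1. $Q\ge0$ is constant.}
We have $(\Im s)^2\le|s-\sqrt Q|\,|s+\sqrt Q|=|P|$. So $\bE\Im s(\ri y)\to0$ as $y\to\infty$, by \eqref{e:P2}. By Proposition~\ref{p:stat}, $\bE\mu$ is $\varrho$ times Lebesgue measure for some $\varrho\ge0$. Hence $\bE\Im s(\ri y)=y\,\bE c+\pi\varrho$, and so $c=0$ and $\mu=0$ almost surely. Thus $s$ is a real constant, and $s^2=Q$ by \eqref{e:P2}.

\step{Case 2. $Q$ is quadratic.}
As $y\to\infty$, we have $s(\ri y)/(\ri y)\to c$ almost surely, while $\|P(\ri y)\|_2=\OO(1)$ by \eqref{e:P2}. So $c^2$ is almost surely the leading coefficient of $Q$. In particular, $c$ is deterministic and positive. There are then real numbers $a$ and $N$ such that
\[
Q(w)=c^2(w-a)^2-c(2N+1-\kappa).
\]
For $y\ge1$, put $\tau(y)=\int(x^2+y^2)^{-1}\rd\mu(x)$. Then $\tau(y)\le Y$ and $\tau(y)\to0$. By \eqref{e:TD} and \eqref{e:det},
\[
|D_{\ri y}s(-\ri y)|\le\frac{\tau(y)}y,\qquad|D_{\ri y}s'(-\ri y)|\le\frac{2\tau(y)}{y^2},\qquad|s(\ri y)|\le6Yy.
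\]
Taking $w=\ri y$ and $\Phi=T(-\ri y)$ in \eqref{e:loop} gives
\[
\bE|T(\ri y)|^2\le C\,\bE[Y\tau(y)]\longrightarrow0.
\]
Also $|s'(\ri y)-c|\le\tau(y)\to0$. Along a suitable sequence $w=\ri y_k\to\ri\infty$, we therefore have $s(w)^2-c^2(w-a)^2\to-2cN$ almost surely. Since $s(w)+c(w-a)\sim2cw$, it follows that
\[
w\,\big(s(w)-c(w-a)\big)\longrightarrow-N.
\]
The real part of the left-hand side is $-y_k^2\tau(y_k)$, which tends to $-\mu(\bR)$. So $\mu(\bR)=N$, and $N$ is a nonnegative integer by Proposition~\ref{p:quant}. The same limit fixes the constant in \eqref{e:rep}, and gives
\[
s(w)=c(w-a)+\sum_{j=1}^N\frac1{x_j-w}.
\]
In particular, $r_I$ is $\cF_I$-measurable for every $I$, and $r_I(u)=c(u-a)$ on $\{\mu(I)=N\}$. Proposition~\ref{p:dlr} with $I=(-R,R)$ and $R\to\infty$ gives the density in (d).
\end{proof}

\subsection{Proof of Proposition~\ref{p:trunc}}

\begin{proof}
Let $s$ be $s_{\rm bulk}$ or $s_{\rm edge}$, and put $n=p_0+2$. Almost surely, some bounded open interval with rational endpoints contains exactly $n$ particles. So we can fix such an interval $I$ with $\bP(\mu(I)=n)>0$. On this event, let $z\in W_n(I)$ be the particles in $I$, and let $\rho$ be their conditional density from Proposition~\ref{p:dlr}.

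Choose disjoint ordered open intervals $J_1,\dots,J_n\subset I$, and nonzero real $h_k\in C_c^\infty(J_k)$ with $\int h_k=0$. Put $h(z)=\prod_kh_k(z_k)$ and $M=\sup|h|/\rho$. The variable $M$ is $\cF_I$-measurable, positive and finite. Define
\[
Z=1+\one_{\mu(I)=n}\,\frac{h(z)}{M\rho(z)}.
\]
Then $0\le Z\le2$ and $\bE Z=1$. Moreover $Z$ is a function of $\mu$ which is not almost surely equal to $1$. Under the probability measure $Z\,\rd\bP$, the function $s$ is therefore particle-generated and has finite moments, but $\mu$ has a different law.

On $\{\mu(I)=n\}$, each of $s(w)$, $s'(w)$ and $D_ws(w')$ is an $\cF_I$-measurable variable plus a sum of one-particle functions of $z_1,\dots,z_n$. The integrand in an equation of level $p\le p_0$ has degree at most $p+1<n$ in these quantities. Given $\cF_I$, it is thus a sum of terms, each of which omits at least one variable $z_k$. The integral of such a term against $h(z)\,\rd z$ vanishes. Hence the equations of all levels $p\le p_0$ still hold under $Z\,\rd\bP$.
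\end{proof}

\end{document}
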